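\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\Dep}{\mathcal{D}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\coLie}{\operatorname{coLie}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Higher logarithms in positive characteristic]{Functional equations for higher logarithms and Goncharov's conjectures in positive characteristic}
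\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kummer found functional equations for the $m$-logarithm up to $m=5$, and Gangl reached $m=7$. We show that in positive characteristic there are non-trivial equations in every weight, by giving an explicit one in $m$ variables for each $m$. For fields of transcendence degree one over $\F_p$ we then prove, in all weights, Goncharov's conjecture that the polylogarithmic complexes compute algebraic $K$-theory, with the higher Bloch groups defined by functional equations. We also prove his depth and freeness conjectures for these fields.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
The logarithm turns products into sums, and the dilogarithm satisfies the 5-term relation. For the higher logarithms
$$\Li_m(z)=\sum_{n\ge1}\frac{z^n}{n^m}$$
functional equations quickly become scarce. Apart from the inversion and distribution relations, which are considered trivial, Kummer found equations for $m\le5$, and Wechsung proved that equations of Kummer's type go no further. Gangl \cite{G1}, to whom we refer for this history, found equations in two variables for $m=6$ and $m=7$. No construction is known which works for all $m$ (cf.~\cite{GR}, \S1.1).

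By a criterion of Zagier \cite{Z} the problem is an algebraic one. A functional equation amounts to a combination $\sum n_i[z_i]$ of elements of a function field with
$$\sum_i n_i\,z_i^{\otimes(m-2)}\otimes\big(z_i\wedge(1-z_i)\big)=0\,,$$
and in this form it makes sense in any characteristic.

The question is central because of Goncharov's programme \cite{Go1}, \cite{Go2}. For an arbitrary field $F$ he divides $\Q[\PP^1(F)]$ by the specializations of all functional equations in weight $m$. From the resulting groups $\CB_m(F)$ he builds complexes $\Gamma(F,m)$, and he conjectures that
\begin{equation}\label{conj}
H^i\,\Gamma(F,m)\ \cong\ \mathrm{gr}^m_\gamma K_{2m-i}(F)\otimes\Q\,.
\end{equation}
His freeness conjecture \cite{Go2} and depth conjecture (\cite{Go3}, Conjecture 7.6) go further and describe all multiple polylogarithms in terms of the $\CB_m(F)$.

Most results on these conjectures concern small weight. For the complexes in weights 3 and 4 see Goncharov \cite{Go1}, Kupers--Rudenko--Sierra \cite{KRS1} and Goncharov--Rudenko \cite{GR}. The depth conjecture holds in weight 4 by Gangl \cite{G2}, and in weight 6 and depth 3 by Matveiakin--Rudenko \cite{MR} and Charlton \cite{Ch}. In arbitrary weight, Rudenko \cite{Ru} bounded the depth by half the weight, and Charlton, Gangl, Radchenko and Rudenko \cite{CGRR} reduced the depth conjecture over quadratically closed fields to its depth one case. Kupers, Rudenko and Sierra \cite{KRS2} showed that multiple polylogarithms span the motivic Lie coalgebra of a number field, and they have comparable results in transcendence degree one over a finite field. These works leave open the passage from multiple to classical polylogarithms.

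\subsection{}
We prove two main results in characteristic $p>0$.
\begin{enumerate}
\item For every $m\ge2$ there is an explicit non-trivial functional equation for the $m$-logarithm in $m$ variables (Theorem \ref{equation} and Proposition \ref{genuine}).
\item For every field of transcendence degree one over $\F_p$, conjecture \eqref{conj} holds in all weights (Theorem \ref{complex}). So do the depth and freeness conjectures (Theorem \ref{depth}).
\end{enumerate}
To our knowledge, $\F_p(t)$ is the first field transcendental over its prime field for which \eqref{conj} is established in all weights. Both results use positive characteristic in an essential way. We do \emph{not} settle whether non-trivial equations exist in every weight in characteristic zero.

The paper is organized as follows. In \S2 we recall Zagier's criterion and Goncharov's groups and compare the two. In \S3 we give the $m$-logarithm equation. In \S4 we state a spanning theorem (Theorem \ref{span}) and deduce Goncharov's conjectures from it. Its proof, which rests on the Riemann hypothesis for curves, is postponed to \S5.

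\section{The criterion for functional equations}

\subsection{}
For a field $K$ put $V_K=K^\times\otimes\Q$, written additively. We regard $\Sym^jV_K$ as the space of symmetric tensors. It is spanned by the powers $a^{\otimes j}$. For $m\ge2$, Zagier's map is
\begin{align*}
\beta_m:\ \Q[\PP^1(K)]&\longrightarrow \Sym^{m-2}V_K\otimes{\textstyle\bigwedge^2}V_K\,,\\
[z]&\longmapsto z^{\otimes(m-2)}\otimes\big(z\wedge(1-z)\big)\,,
\end{align*}
with $[0]$, $[1]$ and $[\infty]$ sent to zero. When $K$ is a function field, the elements of $\ker\beta_m$ are called \emph{functional equations for the $m$-logarithm}.

\subsection{}\label{groups}
Goncharov's groups $\CB_m(K)=\Q[\PP^1(K)]/\CR_m(K)$ are defined by induction on $m\ge 2$, for all fields at once. Write $\{z\}_m$ for the class of $[z]$, and put
$$\delta_2[z]=z\wedge(1-z)\,,\qquad \delta_m[z]=\{z\}_{m-1}\otimes z\ \in\ \CB_{m-1}(K)\otimes V_K\quad(m\ge3)\,,$$
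with $[0]$, $[1]$, $[\infty]$ again sent to zero. Then $\CR_m(K)$ is spanned by $[0]$, $[\infty]$ and the differences $\xi(u)-\xi(u')$. Here $Y$ is a smooth geometrically connected curve over $K$, the points $u,u'$ lie in $Y(K)$, and $\xi$ lies in the kernel of $\delta_m$ for the field $K(Y)$. The construction is functorial for embeddings of fields.

The complex $\Gamma(K,m)$, placed in degrees $1,\dots,m$, is
$$\CB_m(K)\to\CB_{m-1}(K)\otimes V_K\to\dots\to\CB_2(K)\otimes{\textstyle\bigwedge^{m-2}}V_K\to{\textstyle\bigwedge^m}V_K\,.$$
Its differential sends $\{z\}_j\otimes\omega$ to $\{z\}_{j-1}\otimes(z\wedge\omega)$ for $j\ge3$, and to $z\wedge(1-z)\wedge\omega$ for $j=2$.

A common variant of the definition, used for instance in \cite{GR}, admits only $Y=\PP^1$. For rational function fields, and in particular for $\F_q(t)$, all our proofs are valid for this variant too.

\subsection{}
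In positive characteristic the Frobenius map makes it easy to compare the two descriptions.

\begin{prop}\label{compare}
Let $m\ge2$.
\begin{enumerate}
\item[(a)] For any field $K$, the map $\beta_m$ factors through $\CB_m(K)$.
\item[(b)] If $K$ has characteristic $p$, then $\{z^p\}_m=p^m\{z\}_m$ for all $z\in K$.
\item[(c)] If $K=\F_q(t_1,\dots,t_r)$, or if $K$ has transcendence degree one over $\F_p$, then $\beta_m$ is injective on $\CB_m(K)$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $m$. Once (a) is known in weight $m-1$, we have $\beta_m=(\beta_{m-1}\otimes\mathrm{id})\circ\delta_m$ up to the order of the tensor factors. Also $\beta_2=\delta_2$.

(a) Let $\xi$ and $u$ be as in \S\ref{groups}, so that $\beta_m(\xi)=0$. Let $s:V_{K(Y)}\to V_K$ be the leading coefficient with respect to a uniformizer at $u$. If $z(u)\in\{0,1,\infty\}$, then $s(z)\wedge s(1-z)=0$. Hence $s(\beta_m[z])=\beta_m[z(u)]$ for every $z$, and $\beta_m(\xi(u))=0$.

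(b) Over $K(t)$ the element $[t^p]-p^m[t]$ lies in $\ker\delta_m$. For $m=2$ this follows from $1-t^p=(1-t)^p$, and for $m\geq3$ from the induction hypothesis. Now specialize to $t=z$ and $t=0$.

(c) In the second case, functoriality lets us assume that $K=\F_q(X)$ for a smooth geometrically connected curve $X$. In both cases there are then a curve $Y$ over $K$, an embedding $\iota:K\to K(Y)$ and points $u,u'\in Y(K)$ with
$$\iota(z)(u)=z\,,\qquad\iota(z)(u')=z^q\qquad(z\in K)\,.$$
In the first case take $Y=\PP^1$, $\iota(t_i)=(1-t)t_i+t\,t_i^q$, $u=0$ and $u'=1$. In the second take $Y=X\times_{\F_q}K$, let $\iota$ be the pull-back from $X$, and let $u,u'$ be the generic point of $X$ and its Frobenius image.

If $\beta_m(\xi)=0$, then $\delta_m(\xi)=0$ by induction, and so $\delta_m(\iota\xi)=0$. Specializing to $u$ and $u'$ and using (b), we get $(1-q^m)\xi=0$ in $\CB_m(K)$.
\end{proof}

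\section{An $m$-logarithm equation}

\subsection{}
Let $K$ be a field containing $\F_q$. For a finite $\F_q$-subspace $U\subset K$, the polynomial
$$e_U(X)=\prod_{u\in U}(X+u)$$
is additive, that is, $e_U(X+Y)=e_U(X)+e_U(Y)$ (Ore \cite{Ore}).

Fix an $\F_q$-subspace $W\subset K$ of dimension $N\ge1$. For a subspace $U\subset W$ of codimension $c$ put $\mu(U)=(-1)^cq^{c(c-1)/2}$. This is the M\"obius function of the lattice of subspaces, so that
\begin{equation}\label{moebius}
\sum_{U_0\subset U\subset W}\mu(U)=0\qquad\text{for every subspace }U_0\subsetneq W\,.
\end{equation}

\begin{thm}\label{equation}
Let $x,y\in K$ with $x,\,y,\,x-y\notin W$. Then the element
$$\xi_W(x,y)=\sum_{U\subset W}\mu(U)\sum_{a,b\in W/U}\bigg[\frac{e_U(x+a)}{e_U(y+b)}\bigg]$$
is annihilated by $\beta_m$ for $2\le m\le N+1$.
\end{thm}

\begin{proof}
For $u\in W$ let $A_u,B_u,C_u\in V_K$ be the classes of $x+u$, $y+u$ and $x-y+u$. Let $z$ be the argument indexed by $(U,a,b)$. By additivity of $e_U$, the classes of $z$ and $1-z$ are $A-B$ and $C-B$, where
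$$A=\sum_{u\in a+U}A_u\,,\qquad B=\sum_{u\in b+U}B_u\,,\qquad C=\sum_{u\in a-b+U}C_u\,.$$
Therefore
$$\beta_m[z]=(A-B)^{\otimes(m-2)}\otimes(A\wedge C-A\wedge B-B\wedge C)\,.$$
This is a signed sum of words of length $m$ in $A,B,C$, and in each word the last two letters are different.

Fix one word, expand its letters, and consider the term with subscripts $(u_1,\dots,u_m)\in W^m$. It occurs for $(U,a,b)$ exactly when each $u_i$ is congruent modulo $U$ to $a$, $b$ or $a-b$, according as the $i$-th letter is $A$, $B$ or $C$.

Any two of $a$, $b$, $a-b$ determine $a$ and $b$. So the last two conditions say that $(a,b)\equiv(a_0,b_0)\bmod U$, for a pair $(a_0,b_0)\in W^2$ which does not depend on $U$. The other $m-2$ conditions then say that $U$ contains $m-2$ given vectors. If $U_0$ is their span, the total coefficient of our term is $\sum_{U\supset U_0}\mu(U)$. Since $\dim U_0\le m-2<N$, it vanishes by \eqref{moebius}.
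\end{proof}

Take $K=\F_q(x,y,w_1,\dots,w_{m-2})$ and let $W$ be spanned by $1,w_1,\dots,w_{m-2}$. We obtain a functional equation for the $m$-logarithm in $m$ variables. Its arguments are ratios of products of linear forms, and they generate $K$. By Proposition \ref{compare}(c) it is a relation in $\CB_m(K)$. The choice $W=\F_{q^{m-1}}$ gives an equation in two variables.

\subsection{Examples}
For $m=2$ the equation is
$$\bigg[\frac{x^q-x}{y^q-y}\bigg]-\sum_{a,b\in\F_q}\bigg[\frac{x+a}{y+b}\bigg]\,.$$
This is the general dilogarithm equation of Rogers, Wojtkowiak and Zagier (\cite{G1}, Theorem 2.1), written for the map $X\mapsto X^q-X$. Theorem \ref{equation} reaches higher weight by inclusion--exclusion over the intermediate coverings of $e_W$.

For $m=3$ and $q=2$ we have $W=\{0,1,w,w+1\}$, and we get the 29-term equation
$$\bigg[\frac{e_W(x)}{e_W(y)}\bigg]-\sum_{0\ne c\in W}\ \sum_{a,b\in W/\{0,c\}}\bigg[\frac{(x+a)(x+a+c)}{(y+b)(y+b+c)}\bigg]+2\sum_{a,b\in W}\bigg[\frac{x+a}{y+b}\bigg]\,.$$

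\subsection{Non-triviality}
Let $K=k(x,y)$, where $x,y$ are independent variables over a field $k$ containing $\F_q$ and $W$. By a \emph{one-variable equation} we mean an element of $\ker\beta_m$, over any extension of $K$, whose arguments generate a field of transcendence degree at most one over $k$. The inversion, distribution and Frobenius relations are of this kind.

\begin{prop}\label{genuine}
The arguments of $\xi_W(x,y)$ are pairwise algebraically independent over $k$, and $\xi_W(x,y)$ is not a linear combination of one-variable equations. Moreover $\beta_{N+2}(\xi_W(x,y))\ne0$.
\end{prop}

\begin{proof}
The arguments are distinct, since the zeros and poles of each determine $(U,a,b)$. The derivative of $e_U$ is a non-zero constant, so each argument $z$ satisfies $\partial_xz\neq0$ and $\partial_yz=-z\,\partial_xz$. Two distinct arguments thus have non-zero Jacobian, which proves the first assertion.

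Suppose that $\xi_W(x,y)$ is a combination of one-variable equations. Fix one of its arguments $z$, and collect those equations whose arguments are all algebraic over $k(z)$. Their sum lies in $\ker\beta_m$. By the first assertion it is a non-zero multiple of $[z]$ plus terms algebraic over $k$. This is impossible, because $z$ and $1-z$ are multiplicatively independent modulo constants.

Finally, the $A_u,B_u,C_u$ are linearly independent in $V_K$. Let $u_1,\dots,u_N$ be a basis of $W$. The proof of Theorem \ref{equation} shows that $A_{u_1}\otimes\dots\otimes A_{u_N}\otimes(A_0\wedge C_0)$ has coefficient $\mu(W)=1$ in $\beta_{N+2}(\xi_W(x,y))$.
\end{proof}

\begin{rem}
The construction uses a faithful action of $(\Z/p)^N$ on the projective line. Over $\C$ there is none for $N\ge3$, so it has no direct analogue there.
\end{rem}

\section{Goncharov's conjectures in one variable}

In this section $F$ is a field of transcendence degree one over $\F_p$, and $V=V_F$.

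\subsection{The spanning theorem}
Everything will follow from the next statement, which is proved in \S5.

\begin{thm}\label{span}
For every $m\ge2$, the elements $z^{\otimes(m-1)}\otimes(1-z)$ with $z\in F\setminus\{0,1\}$ span $\Sym^{m-1}V\otimes V$.
\end{thm}

For $m=2$ this is the theorem of Bass and Tate \cite{BT} that $K_2(F)$ is a torsion group.

\subsection{The polylogarithmic complexes}
Harder's theorem \cite{Ha}, together with the localization sequence, gives $K_n(F)\otimes\Q=0$ for all $n\ge2$. So for $m\ge2$ conjecture \eqref{conj} asserts that $\Gamma(F,m)$ is acyclic.

\begin{thm}\label{complex}
For every $m\ge2$, the map $\{z\}_m\mapsto z^{\otimes(m-1)}\otimes(1-z)$ is an isomorphism
$$\CB_m(F)\ \cong\ (\Sym^{m-1}V\otimes V)\big/\Sym^mV\,,$$
and the complex $\Gamma(F,m)$ is acyclic. Thus \eqref{conj} holds for $F$ in all weights.
\end{thm}

\begin{proof}
In each positive total degree, the Koszul complex $\Sym^\bullet V\otimes\bigwedge^\bullet V$ with differential $a^{\otimes j}\otimes\omega\mapsto a^{\otimes(j-1)}\otimes(a\wedge\omega)$ is exact. Its differential sends $z^{\otimes(j-1)}\otimes(1-z)$ to $\beta_j[z]$. Theorem \ref{span} and Proposition \ref{compare}(c) therefore give exact sequences
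$$0\to\Sym^jV\to\Sym^{j-1}V\otimes V\to\CB_j(F)\to0$$
for $j\ge2$. This also holds for $j=1$ if the last term is read as $0$.

Tensor these sequences with $\bigwedge^{m-j}V$, for $j=m,\dots,1$. Give the left terms the Koszul differential, and the middle terms the differential
$$a^{\otimes(j-1)}\otimes b\otimes\omega\ \longmapsto\ a^{\otimes(j-2)}\otimes b\otimes(a\wedge\omega)\,.$$
We obtain a short exact sequence of complexes.

The middle complex is the Koszul complex of degree $m-1$ tensored with $V$, so it is exact. The left one is the Koszul complex of degree $m$ without its last term, so its only cohomology is $\bigwedge^mV$, at $j=1$. The right one is $\Gamma(F,m)$ without its last term. Hence the right complex has cohomology only at $j=2$, and the connecting map identifies this cohomology with $\bigwedge^mV$. The connecting map sends $\{z\}_2\otimes\omega$ to $(1-z)\wedge z\wedge\omega$, which up to sign is the last differential of $\Gamma(F,m)$.
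\end{proof}

\subsection{Depth and freeness}
Let $L=\bigoplus_{m\geq1}L_m$ be the cofree Lie coalgebra on $V$, so that $L_m$ is $V^{\otimes m}$ modulo shuffle products. By Harder's theorem this is the motivic Lie coalgebra of $F$. Its cobracket $\delta$ is injective on $L_m$ for $m\ge2$.

Every multiple polylogarithm with arguments in $F$ has a class in $L$, its symbol, whose cobracket is given by Goncharov's formula \cite{Go3}. We use the notation of \cite{CGRR} for these classes. In particular
$$\delta\Li_2(z)=z\wedge(1-z)\,,\qquad\delta\Li_m(z)=\Li_{m-1}(z)\wedge z\quad(m\ge3)\,.$$
Let $\Dep_k\subset L_{\ge2}$ be the span of the multiple polylogarithms of depth at most $k$. Thus $\Dep_1$ is spanned by the $\Li_m(z)$.

The truncated cobracket $\bar\delta$ is the cobracket of $L/L_1=L_{\ge2}$. Let $\CC_k$ be the kernel of its $k$-th iterate $L_{\ge2}\to L_{\ge2}^{\otimes(k+1)}$, with $\CC_0=0$. As for any Lie coalgebra, the $(k-1)$-st iterate induces an injection
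\begin{equation}\label{inj}
\CC_k/\CC_{k-1}\hookrightarrow\coLie_k(\CC_1)\,,
\end{equation}
where $\coLie_k$ denotes the $k$-th tensor power modulo shuffle products. (Dually, the graded Lie algebra of a lower central series is generated in degree one.)

We need two known consequences of Goncharov's formula, valid over any field. First, $\Dep_k\subset\CC_k$ (\cite{MR}, Proposition 4.1). Second (\cite{CGRR}, proof of Theorem 5), the map \eqref{inj} sends the element $\Li_{m-k;\,1,\dots,1}(z_1,\dots,z_k)$ of weight $m$ and depth $k$ to
\begin{equation}\label{top}
\sum_{\substack{m_1+\dots+m_k=m\\ m_i\ge2}}\Li_{m_1}(z_1)\otimes\dots\otimes\Li_{m_k}(z_k)\,.
\end{equation}

\begin{thm}\label{depth}
For all $k\ge1$ we have $\Dep_k=\CC_k$, and the iterated truncated cobracket is an isomorphism
$$\Dep_k/\Dep_{k-1}\ \cong\ \coLie_k\Big(\bigoplus_{m\ge2}\CB_m(F)\Big)\,.$$
Thus the depth conjecture and the freeness conjecture hold for the motivic Lie coalgebra of $F$.
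\end{thm}

\begin{proof}
The map $\delta_m$ is injective on $\CB_m(F)$, and $\delta$ is injective on $L_m$. By induction on $m$, the rule $\{z\}_m\mapsto\Li_m(z)$ therefore identifies $\CB_m(F)$ with the weight $m$ part of $\Dep_1$.

Next we show by induction on $m$ that every $\xi\in\CC_1$ of weight $m$ lies in $\Dep_1$. For $m\ge3$ we have $\delta\xi\in L_{m-1}\otimes V$. The component of the co-Jacobi identity in $\bigwedge^2L_{\ge2}\otimes V$ gives $\delta\xi\in\CC_1\otimes V$, so $\delta\xi\in\CB_{m-1}(F)\otimes V$. Its remaining component says that $\delta\xi$ is a cocycle of degree 2 in $\Gamma(F,m)$. For $m=2$ the same conclusion is trivial. By Theorem \ref{complex} we have $\delta\xi=\delta\eta$ for some $\eta\in\CB_m(F)$, and hence $\xi=\eta$.

For higher $k$ we follow \cite{CGRR}, with the Frobenius relation in place of the distribution relation. Replacing each $z_i$ by $z_i^{p^{s_i}}$ multiplies the term $(m_1,\dots,m_k)$ of \eqref{top} by $p^{s_1m_1+\dots+s_km_k}$, by Proposition \ref{compare}(b). These factors are linearly independent functions of $s_1,\dots,s_k\ge0$. Hence each single term of \eqref{top} lies in the image of $\Dep_k$. Since $\CC_1=\Dep_1$, these terms span $\coLie_k(\CC_1)$. So \eqref{inj} is bijective and $\CC_k=\Dep_k+\CC_{k-1}$. Induction on $k$ finishes the proof.
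\end{proof}

\section{A proof of Theorem \ref{span}}

We use functions $z$ whose zeros and poles are many places of comparatively small degree. The idea of obtaining polylogarithm relations from numbers with only small prime factors goes back to Zagier \cite{Z}. To prove spanning we combine it with a second moment argument in the spirit of the Tur\'an--Kubilius inequality. Steps 0--2 reduce the theorem to Claim \ref{claim} and set up an identity of second moments. Steps 3--6 evaluate that identity.

\medskip
\noindent{\bf Part I: Reformulations.}

\smallskip
0. The statement passes to unions of fields. So we may assume that $F=\F_q(X)$, where $X$ is a smooth projective geometrically connected curve of genus $g$ and class number $h$. The divisor map identifies $V$ with the space of $\Q$-divisors of degree zero. For a place $x$ put $|x|=q^{\deg x}$. For a finite set $S$ of places let $V_S\subset V$ consist of the divisors supported on $S$. We write a divisor as $D=D_+-D_-$, with $D_\pm$ effective and disjoint.

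Take a linear form on $\Sym^{m-1}V\otimes V$ which vanishes on the elements in the theorem. Write $\Phi(a,b)\in\Q$ for its value on $a^{\otimes(m-1)}\otimes b$. Then $\Phi$ is a homogeneous polynomial of degree $m-1$ in $a$, it is linear in $b$, and
\begin{equation}\label{hyp}
\Phi\big(\dv z,\,\dv(1-z)\big)=0\qquad(z\in F\setminus\F_q)\,.
\end{equation}
We must show that $\Phi=0$.

Call a finite set $S$ \emph{large} if it has at least two elements and
\begin{equation}\label{large}
\sum_{x\notin S}\frac1{|x|\,(|x|-1)}<\frac1{10}\,.
\end{equation}
The sum over all places converges, so every finite set is contained in a large one.

\begin{claim}\label{claim}
If $S$ is large, $a\in V_S$, and $b\in V$ is supported outside $S$, then $\Phi(a,b)=0$.
\end{claim}

1. The claim implies the theorem. Let $S$ be large, and choose a $\Q$-divisor $\eta$ of degree one supported outside $S$. For $x\in S$ and $a\in V_S$ put
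$$P_x(a)=\Phi\big(a,\,x-(\deg x)\eta\big)\,.$$
Suppose that $a$ has positive coefficients at all places of $S\setminus\{x\}$. A positive multiple of $a$ is the divisor of a function $z$. Its only pole is $x$, say of order $n$, so $\dv(1-z)=C-nx$ with $C$ supported outside $S$. By \eqref{hyp} and the claim, $nP_x(\dv z)=0$.

Thus the polynomial $P_x$ vanishes on a non-empty open cone in $V_S$, and hence identically. Together with the claim this gives $\Phi=0$ on $V_S\times V$. As $S$ was an arbitrary large set, $\Phi=0$.

\smallskip
2. We turn to the claim. By Zariski density and linearity, we may assume that $a$ and $b$ have integer coefficients and that the support of $a$ is exactly $S$. Fix $j\in\{1,\dots,m\}$ and put
$$w=3ja\,,\qquad k=3m+3\,,\qquad e=\tfrac13\,(2kr+\deg w_-)\in\Z\,.$$
Here $r$ is an integer exceeding the degrees of all places in $S$ and in the support of $b$. We let $r$ tend to infinity. Implied constants may depend on $X$, $m$, $S$ and $a$.

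Let $\Omega$ be the set of tuples $\omega=(x_1,\dots,x_{2k};\,y_1,\dots,y_k)$ of places with $\deg x_i=r$ and $\deg y_i=2r$. The divisor
$$D(\omega)=w+\sum_ix_i-\sum_iy_i$$
has degree zero, and $D(\omega)_-=w_-+\sum y_i$ has degree $3e$.

Let $\CE$ be the set of effective divisors of degree $e$ supported outside $S$. For $C\in\CE$ define a function on $\Omega$ by
$$f_C(\omega)=\Phi\big(D(\omega),\ C-\tfrac13D(\omega)_-\big)\,.$$
Say that a function on a product of finite sets has \emph{order at most $m$} if it is a sum of functions each depending on at most $m$ coordinates. Expanding $\Phi$ multilinearly shows that $f_C$ has order at most $m$.

Let $Z$ be the set of all $(\omega,C_1,C_2,C_3)\in\Omega\times\CE^3$ for which some $z\in F$ satisfies
$$\dv z=D(\omega)\,,\qquad\dv(1-z)=C_1+C_2+C_3-D(\omega)_-\,.$$
By \eqref{hyp} we have $f_{C_1}+f_{C_2}+f_{C_3}=0$ on $Z$. Multiply this by $f_{C_1}$ and sum over $Z$. Since $Z$ is symmetric in $C_2$ and $C_3$, we get
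\begin{equation}\label{moment}
\sum_{Z}f_{C_1}(\omega)\,\big(f_{C_1}(\omega)+2f_{C_2}(\omega)\big)=0\,.
\end{equation}

\medskip
\noindent{\bf Part II: Calculations.}

\smallskip
3. Fix $C_1,C_2\in\CE$ and put $M=C_1+C_2$. Let $\Omega_M\subset\Omega$ be the set of tuples with no coordinate in the support of $M$. It is again a product of $3k$ sets.

Let $\Cl_M$ be the group of divisors prime to $M$, modulo divisors of functions congruent to $1$ modulo $M$. Its degree zero part $\Cl^0_M$ has order
$$h_M=\frac{h\,\varphi(M)}{q-1}\,,\qquad\text{where}\quad\varphi(M)=q^{\deg M}\prod_{x\mid M}\Big(1-\frac1{|x|}\Big)\,.$$
Let $Z_M$ be the set of $\omega\in\Omega_M$ for which $D(\omega)$ is trivial in $\Cl^0_M$.

The points of $Z$ with the given $C_1,C_2$ correspond bijectively to the elements of $Z_M$. Indeed, for a point of $Z$ the divisor of zeros of $1-z$ is $M+C_3$, so $\omega\in Z_M$. Conversely, if $\omega\in Z_M$, there is a unique $z\equiv1\bmod M$ with divisor $D(\omega)$. The divisor of zeros of $1-z$ is then $M+C_3$, with $C_3$ effective of degree $e$. Moreover $C_3$ avoids $S$, because $z$ has a zero or a pole at every place of $S$.

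\smallskip
4. We show that $Z_M$ is evenly distributed in $\Omega_M$. Let $\chi$ be a non-trivial character of $\Cl^0_M$, extended to a character of finite order of $\Cl_M$. By Weil's theorem (cf.~\cite{Ro}, Chapter 9), the product
$$\prod_{x\nmid M}\big(1-\chi(x)T^{\deg x}\big)^{-1}$$
is a polynomial of degree at most $2g-2+\deg M$ whose reciprocal roots have absolute value at most $\sqrt q$.

Let $\rho\in\{r,2r\}$. Since $\deg M=O(r)$, taking the logarithmic derivative shows that the sum of $\chi(x)$ over the places $x\nmid M$ of degree $\rho$ is $O(rq^{\rho/2})$. The number of these places is asymptotic to $q^\rho/\rho$. So the average of $\chi$ over them is $O(r^2q^{-\rho/2})$.

Now prescribe at most $2m$ coordinates of $\omega\in\Omega_M$. The other coordinates have total degree at least $4(k-m)r$. Hence the average of $\chi(D(\omega))$ over them is $O(r^{6k}q^{-2(k-m)r})$. There are $h_M=O(q^{4kr/3})$ characters, and $4k/3-2(k-m)=-2$. By orthogonality of characters, the proportion of completions of the prescribed coordinates which lie in $Z_M$ is
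\begin{equation}\label{equi}
h_M^{-1}\,\big(1+O(r^{6k}q^{-2r})\big)\,,
\end{equation}
uniformly in $M$ and in the prescribed coordinates.

Let $f,f'$ be real functions of order at most $m$ on $\Omega_M$, and use the inner product given by counting measure. In each coordinate, split the functions into constants and functions of mean zero. This gives the orthogonal decomposition of Hoeffding \cite{Ho},
$$f=\sum_{|I|\le m}f_I\,,\qquad\|f_I\|\le\|f\|\,,$$
where $f_I$ depends only on the coordinates in $I$. Each product $f_If'_J$ depends on at most $2m$ coordinates. So by \eqref{equi} and the Cauchy--Schwarz inequality, $h_M\sum_{Z_M}f_If'_J$ differs from $\langle f_I,f'_J\rangle$ by $o(\|f\|\,\|f'\|)$. The number of pairs $(I,J)$ is bounded. Hence, uniformly in $M$, $f$ and $f'$,
\begin{equation}\label{gram}
h_M\sum_{\omega\in Z_M}f(\omega)f'(\omega)=\langle f,f'\rangle+o\big(\|f\|\,\|f'\|\big)\,.
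\end{equation}

\smallskip
5. For $C\in\CE$ let $1_C$ be the indicator function of the set of $\omega\in\Omega$ with no coordinate in the support of $C$. Put $u_C=f_C1_C\in\ell^2(\Omega)$.

Give $\CE$ the probability measure with weights proportional to $1/\varphi(C)$. Write $\EE$ for the expectation over independent $C_1,C_2$, and put $Q=\EE\|u_{C_1}\|^2$. We have
$$\frac1{\varphi(C_1+C_2)}=\frac{1-\eps}{\varphi(C_1)\varphi(C_2)}\,,\qquad\eps=\eps(C_1,C_2)=1-\prod_{x\mid C_1,\ x\mid C_2}\Big(1-\frac1{|x|}\Big)\in[0,1]\,.$$
Inserting step 3 and \eqref{gram} into \eqref{moment}, we obtain
\begin{equation}\label{main}
\EE\Big[(1-\eps)\big(\|u_{C_1}1_{C_2}\|^2+2\langle u_{C_1},u_{C_2}\rangle\big)\Big]=o(1)\cdot Q\,.
\end{equation}

To bound the effect of $\eps$ and $1_{C_2}$, let $G(n)$ be the sum of $1/\varphi(C)$ over the effective divisors $C$ of degree $n$ supported outside $S$, with $G(n)=0$ for $n<0$. Then
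$$\sum_{n\ge0}G(n)T^n=\prod_{x\notin S}\Big(1-\frac{T^{\deg x}}{|x|}\Big)^{-1}\cdot\prod_{x\notin S}\Big(1+\frac{T^{\deg x}}{|x|\,(|x|-1)}\Big)\,.$$
The first factor is the zeta function of $X\setminus S$ evaluated at $T/q$. The second converges absolutely for $|T|<q$ and is positive at $T=1$. So the only singularity in $|T|<q$ is a simple pole at $T=1$, and $G(n)$ tends to a positive limit.

For $x\notin S$ let $p_x$ be the probability that $x\mid C$. Since $\varphi(x+C')\ge(|x|-1)\varphi(C')$, we have
$$p_x\le\frac{G(e-\deg x)}{(|x|-1)\,G(e)}\,.$$
Hence $p_x=O(1/|x|)$ uniformly in $x$ and $r$, and $\limsup_rp_x\le1/(|x|-1)$ for each fixed $x$. By dominated convergence and \eqref{large}, we get $\sum_{x\notin S}p_x/|x|\le1/10$ for large $r$.

Now $\eps$ is at most the sum of $1/|x|$ over the common places of $C_1$ and $C_2$. Also, for a given $\omega$, the probability that $1_{C_2}(\omega)=0$ is $O(q^{-r})$. So for large $r$, averaging over $C_2$ alone gives
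\begin{equation}\label{small}
\EE_{C_2}\,\eps(C_1,C_2)\le\tfrac1{10}\quad\text{for every }C_1\,,\qquad\EE_{C_2}\big(1-1_{C_2}(\omega)\big)\le\tfrac1{10}\quad\text{for every }\omega\,.
\end{equation}

\smallskip
6. By \eqref{small}, the first term of \eqref{main} satisfies
$$\EE\big[(1-\eps)\,\|u_{C_1}1_{C_2}\|^2\big]\ \ge\ \tfrac8{10}\,Q\,.$$
For the second term we use the independence of $C_1,C_2$ and the symmetry of $\eps$:
$$\EE\big[(1-\eps)\langle u_{C_1},u_{C_2}\rangle\big]\ \ge\ \|\EE\,u_{C_1}\|^2-\tfrac12\,\EE\big[\eps\,(\|u_{C_1}\|^2+\|u_{C_2}\|^2)\big]\ \ge\ -\tfrac1{10}\,Q\,.$$
The left side of \eqref{main} is therefore at least $\frac6{10}Q$. For large $r$ this forces $Q=0$, that is, $u_C=0$ for every $C\in\CE$.

Choose a place $x_0$ of degree $e-\deg b_+$. For large $r$ such a place exists and its degree exceeds $2r$. Then $C=b_++x_0$ and $C'=b_-+x_0$ lie in $\CE$ and contain no place of degree $r$ or $2r$. So $f_C=f_{C'}=0$ on all of $\Omega$. Subtracting, we get
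$$\Phi\Big(3ja+\sum_ix_i-\sum_iy_i\,,\ b\Big)=0\qquad\text{for all }\omega\in\Omega\,.$$

The set $\Omega$ does not depend on $j$. Take $r$ large enough for all $j=1,\dots,m$, and fix one $\omega$. The left side is then a polynomial in $j$ of degree at most $m-1$ with $m$ zeros. So its coefficient of $j^{m-1}$, which is $3^{m-1}\Phi(a,b)$, vanishes. This proves Claim \ref{claim}, and with it Theorem \ref{span}.\qed

\end{document}
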